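\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\RR{\mathbb R}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[A universal upper gap]{A universal upper gap for Schr\"odinger operators with convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} \textit{We prove that a Schr\"odinger operator in $\RR^n$ with a convex potential has at most $n$ excited states whose excitation energy is below $102/101$ times the spectral gap. For lattice fields with convex interactions this yields an isolated one-particle state, with a universal lower bound on its spectral weight, at every coupling and uniformly in the volume and the lattice spacing. The proof rests on a Poincar\'e inequality weighted by the Hessian of the logarithm of the ground state.}

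\medskip
\noindent\textbf{Keywords.} Upper gap, convex potentials, Dirichlet eigenvalues, Bochner formula, one-particle states.

\section{Introduction}

The upper gap problem asks whether the lowest excitations of a system of interacting oscillators are single particles, separated in energy from the other excited states. Consider
$$ \cH = -\Delta + V \qquad \text{in } \RR^n, $$
with eigenvalues $E_0 < E_1 \leq E_2 \leq \ldots$ repeated according to multiplicity, and write
$$ \lambda_k = E_k - E_0 $$
for the excitation energies. When $V$ is a positive-definite quadratic form, at most $n$ of the numbers $\lambda_1, \lambda_2, \ldots$ lie below $2\lambda_1$, one for each normal mode. The problem is to find a threshold of this kind in the presence of a strong interaction. To be of use in a thermodynamic or continuum limit, the threshold must be proportional to $\lambda_1$ and independent of $n$.

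\smallskip
At weak coupling, the upper gap for $P(\phi)_2$ fields was established by Glimm, Jaffe and Spencer \cite{GJS}. For ferromagnetic interactions, correlation inequalities give non-perturbative information, see Simon \cite{Simon} and Spencer \cite{Spencer}. Sj\"ostrand \cite{Sj} and Bach, Jecko and Sj\"ostrand \cite{BJS} isolated the lowest band of the Witten Laplacian in a semiclassical regime.

For a general convex $V$ the ground state $\psi$ is log-concave, by Brascamp and Lieb \cite{BL}. The results of Klartag \cite{K09} and Barthe and Klartag \cite{BK} on log-concave measures then give the strict inequality $\lambda_{n+1} > \lambda_1$. Its quantitative form is
\begin{equation}\label{eq_old}
\lambda_{n+1} \geq \lambda_1 + \kappa \qquad \text{whenever} \qquad -2\nabla^2 \log \psi \geq \kappa \cdot \mathrm{Id},
\end{equation}
see Bonnefont and Joulin \cite{BJ}. The number $\kappa$ may be zero, or arbitrarily small compared with $\lambda_1$. To our knowledge, no bound $\lambda_{n+1} \geq (1+c)\lambda_1$ with a universal $c > 0$ was known. We prove such a bound for all convex potentials.

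Call $V: \RR^n \to (-\infty, +\infty]$ \emph{admissible} if it is convex, lower semi-continuous, finite on some open ball, and tends to infinity at infinity. The operator $\cH$ is defined by the form $\int (|\nabla u|^2 + V u^2)$ on the functions $u \in H^1(\RR^n)$ for which this integral is finite. Its spectrum is discrete and $E_0$ is simple.

\begin{theorem}\label{thm_gap}
For any $n \geq 1$ and any admissible $V$ in $\RR^n$,
$$ \lambda_{n+1} \geq \frac{102}{101}\, \lambda_1. $$
More generally, for any $k \geq 1$,
\begin{equation}\label{eq_cluster}
\lambda_{nk+1} \left( \lambda_{nk+1} - \lambda_k \right) \geq \frac{\lambda_1^2}{100}.
\end{equation}
Consequently, for any $K \geq 1$ at most $(n+1)^{100K^2}$ excitation energies lie in $(0, K\lambda_1]$.
\end{theorem}

The index $n+1$ cannot be lowered, since $\lambda_1 = \lambda_n$ for $V(x) = |x|^2$. We may take $V = 0$ on a convex body and $V = +\infty$ outside. Thus the Dirichlet eigenvalues $\nu_1 < \nu_2 \leq \ldots$ of any bounded convex domain in $\RR^n$ satisfy
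\begin{equation}\label{eq_dirichlet}
\nu_{n+2} - \nu_2 \geq \frac{\nu_2 - \nu_1}{101}.
\end{equation}
In the plane, the qualitative statement $\nu_4 > \nu_2$ goes back to Lin \cite{Lin}. Combining (\ref{eq_old}) with the log-concavity estimate of Andrews and Clutterbuck \cite{AC} gives $\nu_{n+2} - \nu_2 \geq 2\pi^2/d^2$, where $d$ is the diameter. This does not imply (\ref{eq_dirichlet}), because $d^2(\nu_2 - \nu_1)$ is unbounded, even among planar convex domains.

\smallskip
The low-lying states are few because linear functions detect all of them. Normalize $\psi \geq 0$ so that $\int \psi^2 = 1$. For a finite linear combination $u$ of eigenfunctions, set
$$ Du = \int_{\RR^n} x \, \psi \cdot (\cH - E_0) u \, dx. $$

\begin{theorem}\label{thm_dipole}
Let $V$ be admissible, and let $u \perp \psi$ be a finite linear combination of eigenfunctions with $\| u \|_2 = 1$. Then,
\begin{equation}\label{eq_dipole}
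\lambda_1 |Du|^2 + \big\langle (\cH - E_0)(\cH - E_1) u, u \big\rangle \geq \frac{\lambda_1^2}{100}.
\end{equation}
In particular, every normalized first excited state satisfies $\lambda_1 \left| \int x u \psi \right|^2 \geq 1/100$.
\end{theorem}

For comparison, if $u_0 = \psi, u_1, u_2, \ldots$ is an orthonormal basis of eigenfunctions, then for any $\theta \in \mathbb C^n$,
\begin{equation}\label{eq_sum}
\sum_{k \geq 1} \lambda_k \left| \int_{\RR^n} (x \cdot \theta) \, u_k \psi \right|^2 \leq |\theta|^2.
\end{equation}
This is the half of the Thomas--Reiche--Kuhn sum rule that we need. Hence a first excited state always carries one percent of the sum rule in some direction.

\smallskip
Now let $\Lambda$ be a finite abelian group, such as a discrete torus. Let $V$ be an admissible potential on $\RR^\Lambda$ that is invariant under the translations of $\Lambda$. An example is
$$ V(x) = \sum_{a \in \Lambda} P(x_a) + \sum_{a \sim b} Q(x_a - x_b), $$
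with arbitrary convex $P, Q \geq 0$ such that $P$ tends to infinity at infinity. For a character $p$ of $\Lambda$ put $\phi_p(x) = |\Lambda|^{-1/2} \sum_a p(a) x_a$. A state has \emph{momentum} $p$ if it transforms under translations in the same way as $\phi_p$. The \emph{mass} is $m = \lambda_1$, and the spectral measure of the field at momentum $p$ is
$$ \rho_p = \sum_{k \geq 1} \lambda_k \, |\langle u_k, \phi_p \psi \rangle|^2 \, \delta_{\lambda_k}. $$
By (\ref{eq_sum}), its total mass is at most one.

\begin{corollary}[``isolated one-particle states'']\label{cor_lattice}
For each $p$, the states of momentum $p$ with excitation energy in $(0, 1.005\, m]$ form a space of dimension at most one. If this space is trivial then $\rho_p$ vanishes on that interval. Otherwise, $\rho_p$ consists there of a single atom of mass at least $1/250$. If $p$ is the momentum of a first excited state, the atom is at $m$ and has mass at least $1/100$.
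\end{corollary}

The constants do not depend on $\Lambda$ or on $V$, and a positive factor in front of $\Delta$ is removed by rescaling. Hence the conclusion passes to limits. Consider any sequence of such models whose masses tend to some $m \in (0, \infty)$, with $p$ chosen as the momentum of a first excited state. Every vague limit point of $\rho_p$ then has an atom at $m$ of mass at least $1/100$, and no other mass in $(0, 1.005\, m)$.

This settles the upper gap problem for lattice fields with convex interactions, uniformly in all cutoffs. We do not construct infinite-volume or continuum limits here. Non-convex interactions, such as the Wick-ordered $\phi^4$ interaction, are not covered.

\smallskip
All of the above follows from one inequality. We call $V$ \emph{regular} if $V(x) = \eps |x|^2 + U(x)$, where $\eps > 0$ and $U$ is a smooth convex function whose derivatives of every positive order are bounded. In this case we write
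$$ d\mu = \psi^2 dx = e^{-W} dx, \qquad H = \nabla^2 W, \qquad \cF = \{ f \, ; \, f\psi \in \cS \}, $$
where $\cS$ is the space of real Schwartz functions on $\RR^n$.

\begin{theorem}[``Hessian-weighted Poincar\'e inequality'']\label{thm_hess}
Let $V$ be regular. Then for any $f \in \cF$,
\begin{equation}\label{eq_hess}
\int_{\RR^n} \langle H \nabla f, \nabla f \rangle \, d\mu \geq \frac{\lambda_1^2}{100} \Var_\mu(f).
\end{equation}
\end{theorem}

The Brascamp--Lieb inequality \cite{BL} bounds the variance using the weight $H^{-1}$, for any log-concave measure. In (\ref{eq_hess}) the weight is $H$ itself, and log-concavity of $\mu$ is not enough, see Section \ref{sec_rem}. We use the convexity of $V$ a second time, through the Riccati equation satisfied by $H$.

Several ideas in the proof have earlier sources. The Riccati equation is classical in the study of log-concavity of ground states, see e.g. Singer, Wong, Yau and Yau \cite{SWYY}. To pass from (\ref{eq_hess}) to (\ref{eq_dipole}) we apply the Poincar\'e inequality to the partial derivatives inside the Bochner formula, as in Klartag \cite[Proposition 2.3]{K23}. Recursion on derivatives appears in the recent proofs of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BaK, BKL, SZ}. E.~Milman \cite{Mil} closes such a recursion by applying an optimal inequality to the derivatives of its own extremizer, and we do likewise. The KLS theorem itself is not used.

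\smallskip
Section \ref{sec_forms} contains three inequalities that compare a function with its derivatives. The results stated above are proven in Section \ref{sec_proof}. We write $\partial_i$ for partial derivatives and $\| \cdot \|_{HS}$ for the Hilbert--Schmidt norm. Scalar operators act on vector fields and matrix fields entry by entry. Functions are real-valued, except when momenta are involved.

\section{Quadratic forms and differentiation}\label{sec_forms}

We begin with two standard lemmas, which are proven in the Appendix. The first one reduces matters to regular potentials.

\begin{lemma}\label{lem_approx}
Let $V$ be admissible. There exist regular potentials $V^{(j)}$, with orthonormal eigenbases $(u_k^{(j)})_{k \geq 0}$, and an orthonormal eigenbasis $(u_k)_{k \geq 0}$ for $V$, such that for every $k$, as $j \to \infty$,
$$ E_k^{(j)} \longrightarrow E_k \qquad \text{and} \qquad \int_{\RR^n} x \, u_k^{(j)} u_0^{(j)} \longrightarrow \int_{\RR^n} x \, u_k u_0. $$
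Moreover, $|x| u_0 \in L^2(\RR^n)$ and (\ref{eq_sum}) holds.
\end{lemma}

For the rest of this section $V$ is regular. The map $f \mapsto f\psi$ conjugates $\cH - E_0$ to the non-negative operator
$$ L = -\Delta + \nabla W \cdot \nabla $$
in $L^2(\mu)$, whose eigenvalues are $0 < \lambda_1 \leq \lambda_2 \leq \ldots$ We give $\cF$ the topology induced from $\cS$.

\begin{lemma}\label{lem_reg}
The derivatives of $W$ grow at most polynomially. The space $\cF$ contains the polynomials and the eigenfunctions of $L$, and it is preserved by $\partial_i$, $L$, $(L+1)^{-1}$ and $e^{-tL}$. For $f \in \cF$, the curve $t \mapsto e^{-tL} f$ is continuously differentiable in $\cF$ on $[0, \infty)$ and converges in $\cF$ to $\int f d\mu$ as $t \to \infty$.
\end{lemma}

Lemma \ref{lem_reg} justifies all the integrations by parts below. We also use the theorem of Brascamp and Lieb \cite[Section 6]{BL} that $\psi(x) e^{\sqrt{\eps} |x|^2/2}$ is log-concave whenever $V - \eps |x|^2$ is convex. That is,
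\begin{equation}\label{eq_BL}
H \geq 2 \sqrt{\eps} \cdot \mathrm{Id}.
\end{equation}
The equation for the ground state reads $V - E_0 = |\nabla W|^2/4 - \Delta W/2$. Differentiating it twice gives the Riccati equation
\begin{equation}\label{eq_riccati}
LH + H^2 = 2 \nabla^2 V \geq 0.
\end{equation}
Define two symmetric bilinear forms on $\cF$ by
$$ B(f,g) = \int \langle H \nabla f, \nabla g \rangle \, d\mu, \qquad G(f,g) = \int f \cdot L(L+1)^{-1} g \, d\mu, $$
and abbreviate $B(f) = B(f,f)$ and $G(f) = G(f,f)$. Both forms are unchanged when a constant is added to $f$ or $g$. By the spectral theorem,
\begin{equation}\label{eq_G}
0 \leq G(f) \leq \Var_\mu(f).
\end{equation}
The commutation relation $\nabla L f = L \nabla f + H \nabla f$ yields the Bochner formula
\begin{equation}\label{eq_bochner}
\int (Lf)^2 d\mu = \int \| \nabla^2 f \|_{HS}^2 \, d\mu + B(f).
\end{equation}

\begin{proposition}\label{prop_forms}
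For any $f \in \cF$,
\begin{align}
B(f, Lf) & \geq \sum_{i=1}^n B(\partial_i f) + \frac12 \int |H \nabla f|^2 d\mu, \label{eq_a} \\
G(f, Lf) & \geq \sum_{i=1}^n G(\partial_i f) + B\big( (L+1)^{-1} f \big), \label{eq_b} \\
\Cov_\mu(f, Lf) & = \sum_{i=1}^n \Var_\mu(\partial_i f) + \left| \int \nabla f \, d\mu \right|^2. \label{eq_c}
\end{align}
\end{proposition}

\begin{proof}
Set $v = \nabla f$. By the commutation relation,
$$ B(f, Lf) = \int \langle Hv, Lv \rangle \, d\mu + \int |Hv|^2 d\mu. $$
We integrate by parts twice, using $2\langle (\partial_i H) v, \partial_i v \rangle = \sum_{j,k} \partial_i H_{jk} \, \partial_i (v_j v_k)$:
\begin{align*}
\int \langle Hv, Lv \rangle \, d\mu & = \sum_i \int \big[ \langle H \partial_i v, \partial_i v \rangle + \langle (\partial_i H) v, \partial_i v \rangle \big] d\mu \\
& = \sum_i B(\partial_i f) + \frac12 \int \langle (LH) v, v \rangle \, d\mu.
\end{align*}
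According to (\ref{eq_riccati}), the last term is at least $-\frac12 \int |Hv|^2 d\mu$. This proves (\ref{eq_a}).

For (\ref{eq_b}), let $h = (L+1)^{-1} f$, and write $(\cdot, \cdot)$ for the scalar product of functions or of vector fields in $L^2(\mu)$. Since $L+1$ is positive,
$$ \big( v, (L+1)^{-1} v \big) \geq 2 (v, \nabla h) - \big( \nabla h, (L+1) \nabla h \big). $$
Here $(v, \nabla h) = (Lf, h)$. By (\ref{eq_bochner}),
$$ \big( \nabla h, (L+1) \nabla h \big) = (Lh, Lh) - B(h) + (Lh, h) = (Lf, h) - B(h). $$
Hence $(v, (L+1)^{-1} v) \geq (Lf, h) + B(h)$, and therefore
$$ \sum_i G(\partial_i f) = (v,v) - \big( v, (L+1)^{-1} v \big) \leq (Lf, f - h) - B(h). $$
Since $f - h = L(L+1)^{-1} f$, this is (\ref{eq_b}). Finally, both sides of (\ref{eq_c}) equal $\int |\nabla f|^2 d\mu$.
\end{proof}

\section{Universal bound for the upper gap}\label{sec_proof}

Assume that $V$ is regular. Replacing $V(x)$ by $s^2 V(sx)$ multiplies all excitation energies by $s^2$ and leaves the assertion of Theorem \ref{thm_hess} unchanged. We may thus normalize
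$$ \lambda_1 = 1. $$
For $f \in \cF$ with $\int f d\mu = 0$ and for $t \geq 0$, denote
$$ f_t = e^{-tL} f, \qquad y(t) = \int \nabla f_t \, d\mu \in \RR^n, \qquad N(f) = \int_0^\infty \Var_\mu \big( (L+1)^{-1} f_t \big) \, dt. $$
Let $\sigma$ be the spectral measure of $f$ with respect to $L$. It is supported in $[1, \infty)$, and
\begin{equation}\label{eq_N}
N(f) = \int_1^\infty \frac{d\sigma(s)}{2s(s+1)^2}.
\end{equation}

\begin{lemma}\label{lem_y}
For any such $f$,
\begin{equation}\label{eq_yprime}
|y'(t)|^2 \leq \int |H \nabla f_t|^2 d\mu \qquad \qquad (t \geq 0).
\end{equation}
Furthermore, for any $M \geq 3/2$,
\begin{equation}\label{eq_interp}
\int_0^\infty |y|^2 dt \leq \frac{8M^2}{\pi^2} \int_0^\infty |y'|^2 dt + (16M + 4) e^{-2M} N(f).
\end{equation}
\end{lemma}

\begin{proof}
The entries of $L \nabla f_t$ have mean zero. Hence
$$ y'(t) = -\int \nabla L f_t \, d\mu = -\int H \nabla f_t \, d\mu, $$
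and (\ref{eq_yprime}) follows from Jensen's inequality. If $t \geq 3/2$ then $s \mapsto 2s^2 (s+1)^2 e^{-2st}$ is non-increasing on $[1, \infty)$, because its logarithmic derivative is at most $3 - 2t$. Thus, by (\ref{eq_N}),
\begin{equation}\label{eq_tail}
|y(t)|^2 \leq \int |\nabla f_t|^2 d\mu = \int_1^\infty s e^{-2st} d\sigma(s) \leq 8 e^{-2t} N(f) \qquad (t \geq 3/2).
\end{equation}
In particular $\int_M^\infty |y|^2 dt \leq 4 e^{-2M} N(f)$. The function $y - y(M)$ vanishes at an endpoint of $[0,M]$, so Wirtinger's inequality gives
$$ \int_0^M |y|^2 dt \leq 2 \left( \frac{2M}{\pi} \right)^2 \int_0^M |y'|^2 dt + 2M |y(M)|^2. $$
We bound $|y(M)|^2$ by (\ref{eq_tail}) and add the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_hess}]
Let
$$ b = \inf \frac{B(f)}{\Var_\mu(f)}, \qquad \qquad \beta = \inf \frac{B(f) + b \, G(f)}{\Var_\mu(f)}, $$
where the infima run over all non-constant $f \in \cF$. By (\ref{eq_BL}) we have $b \geq 2\sqrt{\eps} > 0$, and by (\ref{eq_G}) we have $\beta \leq 2b$. Suppose for a contradiction that $b < 1/100$. The symmetric form
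$$ X = B + b \, G - \beta \Cov_\mu $$
is non-negative on $\cF$. We apply this fact to each of the derivatives $\partial_i g$ of a function $g \in \cF$. Together with Proposition \ref{prop_forms}, it gives
\begin{align*}
X(g, Lg) & \geq \frac12 \int |H \nabla g|^2 d\mu + b \, B\big( (L+1)^{-1} g \big) - \beta \left| \int \nabla g \, d\mu \right|^2 \\
& \geq \frac12 \int |H \nabla g|^2 d\mu + b^2 \Var_\mu \big( (L+1)^{-1} g \big) - 2b \left| \int \nabla g \, d\mu \right|^2.
\end{align*}
Let $f \in \cF$ have mean zero. Then $\frac{d}{dt} X(f_t, f_t) = -2X(f_t, Lf_t)$, and $X(f_t, f_t) \to 0$ as $t \to \infty$ by Lemma \ref{lem_reg}. We substitute $g = f_t$, integrate over $t$ and use (\ref{eq_yprime}):
$$ X(f,f) \geq \int_0^\infty |y'|^2 dt + 2b^2 N(f) - 4b \int_0^\infty |y|^2 dt. $$
Now apply (\ref{eq_interp}) with $M = 1/(2\sqrt{b}) > 5$. Since $32 b M^2 = 8$, we obtain
\begin{equation}\label{eq_gain}
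X(f,f) \geq \left( 1 - \frac{8}{\pi^2} \right) \int_0^\infty |y'|^2 dt + 2b \gamma N(f) \geq 2b\gamma N(f),
\end{equation}
where
$$ \gamma = b - (32M + 8) e^{-2M} = \frac{1}{4M^2} - (32M+8) e^{-2M}. $$
The number $\gamma$ is positive. Indeed, $4M^2 (32M + 8) e^{-2M}$ is decreasing for $M \geq 5$, and at $M = 5$ it equals $16800 \, e^{-10} < 1$.

By the definition of $\beta$, there are functions $f^{(j)} \in \cF$ of mean zero and variance one with $X(f^{(j)}, f^{(j)}) \to 0$. The numbers $B(f^{(j)})$ are bounded. Hence (\ref{eq_BL}) shows that $\int |\nabla f^{(j)}|^2 d\mu \leq A$ for some finite $A$ independent of $j$. In other words, the spectral measure of $f^{(j)}$ is a probability measure whose mean is at most $A$. The integrand in (\ref{eq_N}) is convex and decreasing, so by Jensen's inequality,
$$ N(f^{(j)}) \geq \frac{1}{2A(A+1)^2}. $$
This contradicts (\ref{eq_gain}) for large $j$. Therefore $b \geq 1/100$.
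\end{proof}

From now on $\lambda_1$ is no longer normalized.

\begin{proof}[Proof of Theorem \ref{thm_dipole}]
Write $u = \sum_{k=1}^K c_k u_k$. Inequality (\ref{eq_dipole}) reads
$$ \lambda_1 \left| \sum_{k=1}^K c_k \lambda_k \int x \, u_k u_0 \right|^2 + \sum_{k=1}^K \lambda_k (\lambda_k - \lambda_1) c_k^2 \geq \frac{\lambda_1^2}{100} \sum_{k=1}^K c_k^2. $$
By Lemma \ref{lem_approx}, it suffices to prove it for a regular $V$. Set $f = u/\psi$, which has mean zero and variance one, and note that $Du = \int x \, Lf \, d\mu = \int \nabla f \, d\mu$. We use (\ref{eq_bochner}), the Poincar\'e inequality for each $\partial_i f$, and Theorem \ref{thm_hess}:
$$ \int (Lf)^2 d\mu \geq \lambda_1 \left( \int |\nabla f|^2 d\mu - |Du|^2 \right) + \frac{\lambda_1^2}{100}. $$
This is (\ref{eq_dipole}). For a first excited state, the second term in (\ref{eq_dipole}) vanishes and $Du = \lambda_1 \int x u \psi$.
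\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
By Lemma \ref{lem_approx} we may assume that $V$ is regular when proving (\ref{eq_cluster}). Let $\varphi_\ell = u_\ell / \psi$ be the eigenfunctions of $L$. The $nk$ linear conditions
$$ \int \partial_i f \cdot \varphi_\ell \, d\mu = 0 \qquad \qquad (1 \leq i \leq n, \ \ 0 \leq \ell \leq k-1) $$
have a solution $f = \sum_{\ell=1}^{nk+1} c_\ell \varphi_\ell$ with $\sum_\ell c_\ell^2 = 1$. For this function, $\int \| \nabla^2 f \|_{HS}^2 \, d\mu \geq \lambda_k \int |\nabla f|^2 d\mu$. From (\ref{eq_bochner}) and Theorem \ref{thm_hess},
$$ \sum_{\ell=1}^{nk+1} \lambda_\ell (\lambda_\ell - \lambda_k) \, c_\ell^2 \geq \frac{\lambda_1^2}{100}. $$
Each coefficient $\lambda_\ell (\lambda_\ell - \lambda_k)$ is at most $\lambda_{nk+1} (\lambda_{nk+1} - \lambda_k)$, and (\ref{eq_cluster}) follows.

For $k = 1$, the ratio $r = \lambda_{n+1}/\lambda_1 \geq 1$ satisfies $r(r-1) \geq 1/100$. Since $102/101^2 < 1/100$, we get $r \geq 102/101$.

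For the last assertion, define $k_0 = 1$ and $k_{j+1} = n k_j + 1$, so that $k_j \leq (n+1)^j$. By (\ref{eq_cluster}) we have $\lambda_{k_{j+1}}^2 \geq \lambda_{k_j}^2 + \lambda_1^2/100$, whence $\lambda_{k_j}^2 \geq (1 + j/100) \lambda_1^2$. Thus $\lambda_{k_j} > K \lambda_1$ for $j = \lfloor 100 K^2 \rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_lattice}]
Inequality (\ref{eq_dipole}) is homogeneous, and it extends to complex-valued $u$ by adding the inequalities for the real and imaginary parts. Let $u$ be a unit vector of momentum $p$ in the spectral subspace of $\cH - E_0$ corresponding to $(0, 1.005\,m]$. Then,
$$ |Du|^2 \geq \left( \frac{1}{100} - 1.005 \cdot 0.005 \right) m = 0.004975 \, m. $$
The ground state is translation-invariant, so $(\cH - E_0)u$ is orthogonal to $\phi_q \psi$ for all $q \neq p$. By Parseval's identity on $\Lambda$,
$$ |Du| = \big| \langle (\cH - E_0) u, \phi_p \psi \rangle \big|. $$
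Thus a single linear functional is injective on the space in question, and its dimension is at most one.

Only states of momentum $p$ contribute to $\rho_p$. If the space is spanned by $u$, then $u$ is an eigenfunction with an excitation energy $\omega \leq 1.005\,m$. The mass of $\rho_p$ at $\omega$ is $|Du|^2/\omega \geq 0.004975/1.005 > 1/250$. When $\omega = m$, Theorem \ref{thm_dipole} gives the bound $1/100$.
\end{proof}

\section{Remarks}\label{sec_rem}

Theorem \ref{thm_gap} does not hold for the Laplacian of a general log-concave measure. For the density proportional to $e^{-x}$ on $[0, \ell]$, the non-zero Neumann eigenvalues are $1/4 + \pi^2 k^2/\ell^2$. Their ratios tend to one as $\ell \to \infty$, although the KLS inequality holds for these measures. Nor can convexity of $V$ be weakened to having a single well. For a fixed square well at the center of a long interval, all of the ratios $\lambda_k/\lambda_1$ tend to one.

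\smallskip
In the terminology of \cite{K23}, Theorem \ref{thm_dipole} says that every first eigenfunction $f$ of $L$ has a preferred direction:
$$ \left| \int \nabla f \, d\mu \right|^2 \geq \frac{1}{100} \int |\nabla f|^2 d\mu. $$
Together with the Cauchy--Schwarz inequality and (\ref{eq_sum}), it gives
$$ \frac{1}{100} \leq \lambda_1 \cdot \| \Cov(\psi^2 dx) \|_{op} \leq 1. $$
Up to the value of the constant, this last estimate is a special case of the KLS theorem \cite{BaK, BKL, SZ}.

\smallskip
The proof of Corollary \ref{cor_lattice} applies to any group of orthogonal symmetries of $V$, since $D$ embeds the low-energy space equivariantly into $\mathbb C^n$. For fields with $N$ components there are at most $N$ states of each momentum with excitation energy in $(0, 1.005\,m]$. If $V$ is even, then $Du = 0$ for all even $u$. In that case every even excited state has excitation energy at least $(102/101)\lambda_1$.

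\smallskip
We made no attempt to optimize the constants, and we do not know the infimum of $\lambda_{n+1}/\lambda_1$. It is smaller than the harmonic value $2$: for $V(x) = |x|$ on the line, the zeros of the Airy function and its derivative give $\lambda_2/\lambda_1 \approx 1.69$. In this example $\lambda_k$ grows like $k^{2/3}$. We do not know whether the exponent $100K^2$ in Theorem \ref{thm_gap} can accordingly be lowered to a constant multiple of $K^{3/2}$.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem_reg}]
Let $\cH_0 = -\Delta + \eps |x|^2$. For an integer $s \geq 0$, let $\Sigma^s$ be the space of all $u$ with $x^\alpha \partial^{\alpha'} u \in L^2(\RR^n)$ whenever $|\alpha| + |\alpha'| \leq s$. This is the domain of $\cH_0^{s/2}$. Multiplication by $U$ is bounded from $\Sigma^{s+1}$ to $\Sigma^s$, so the domain of $\cH$ is $\Sigma^2$ by the Kato--Rellich theorem. Applying the identity $\cH_0 u = \cH u - Uu$ repeatedly, we see that the domain of $\cH^k$ is $\Sigma^{2k}$, with equivalent norms. Hence $\cS$ is the intersection of the domains of the powers of $\cH$, and its topology is given by their graph norms. The assertions about eigenfunctions, $L$, $(L+1)^{-1}$ and $e^{-tL}$ now follow from the spectral theorem. Since $\psi \in \cS$, the polynomials belong to $\cF$.

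Next, fix $x \in \RR^n$ and set $r = 1/(1 + |x|)$. The positive function $z \mapsto \psi(x + rz)$ solves $\Delta w = qw$ in the unit ball, where $q(z) = r^2 (V(x + rz) - E_0)$. Each derivative of $q$, as well as $q$ itself, is bounded uniformly in $x$. Harnack's inequality and interior elliptic estimates yield
$$ |\partial^\alpha \psi(x)| \leq C_\alpha (1 + |x|)^{|\alpha|} \psi(x), $$
with $C_\alpha$ independent of $x$. Therefore the derivatives of $W = -2 \log \psi$ grow at most polynomially. The formula $\psi \, \partial_i f = \partial_i (f\psi) + f \psi \, \partial_i W/2$ shows that $\partial_i$ maps $\cF$ continuously into itself.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_approx}]
Since $V$ is admissible, $V(x) \geq a|x| - a'$ for some $a, a' > 0$. For integers $j \geq a$, the functions
$$ V_j(x) = \inf_z \big[ V(z) + j|x - z| \big] $$
are convex and Lipschitz, obey the same lower bound, and increase to $V$. Let $U_j$ be a mollification of $V_j$ with $|U_j - V_j| \leq 1/j$. Smooth compactly-supported functions are a form core for $-\Delta + U_j$. By the min-max principle we may thus choose $\eps_j > 0$ so that the regular potential $V^{(j)} = U_j + \eps_j |x|^2$ satisfies
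\begin{equation}\label{eq_upper}
E_k^{(j)} \leq E_k + 2/j \qquad \qquad (k \leq j).
\end{equation}

For a fixed $k$, the functions $u_k^{(j)}$ are bounded in $H^1(\RR^n)$, and $\int |x| \, |u_k^{(j)}|^2$ is bounded. After passing to a subsequence, $u_k^{(j)} \to u_k$ in $L^2$ and weakly in $H^1$, and $E_k^{(j)}$ converges, for every $k$. The limits $u_k$ are orthonormal. For $j \geq i$ we have $V^{(j)} \geq V_i - 1/j$. We use lower semi-continuity as $j \to \infty$, then monotone convergence as $i \to \infty$, and finally (\ref{eq_upper}). This gives
$$ \int \big( |\nabla u_k|^2 + V u_k^2 \big) \leq \lim_{j \to \infty} E_k^{(j)} \leq E_k. $$
By induction on $k$ and the variational characterization of $E_k$, both inequalities are equalities and $u_k$ is an eigenfunction with eigenvalue $E_k$. Hence the $u_k$ form an eigenbasis.

For a regular potential, (\ref{eq_sum}) holds with equality, since its left-hand side is the Dirichlet energy of the linear function $x \cdot \theta$. In particular, the covariance matrix of $|u_0^{(j)}|^2 dx$ is at most $\mathrm{Id}/\lambda_1^{(j)}$. The barycenters are bounded and $\lambda_1^{(j)} \to \lambda_1 > 0$, so the functions $x u_0^{(j)}$ are bounded in $L^2$. They therefore converge weakly to $x u_0 \in L^2$. Pairing them with the strongly convergent sequence $u_k^{(j)}$ proves the convergence of the integrals in the lemma. Inequality (\ref{eq_sum}) for $V$ follows from Fatou's lemma.
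\end{proof}

\end{document}
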